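# Efficient estimation of jump activity in noisy semimartingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asset prices are commonly modelled as semimartingales, and at high frequencies are observed only through microstructure noise. We determine how accurately the jump activity index $\beta$ can be estimated from such data. With $n$ observations, volatility $\sigma_t$, and noise of Fisher information $I$, the data are asymptotically as informative about $\beta$ as a perfect record of the jumps larger than $((2-\beta)\sigma_t\log n/\sqrt{nI})^{1/2}$. The optimal rate is thus $(\log^2 n/n)^{\beta/8}$, and the optimal variance is explicit. We give an estimate attaining both, together with confidence intervals, without knowledge of the volatility, jump intensity or noise distribution.

## 1. Introduction

Models of asset prices usually combine a drift, a diffusion and a jump process. The jump activity index describes how quickly the jumps accumulate as their size shrinks. It distinguishes between many of the standard models, and it governs how well volatility can be estimated [Jacod and Reiss (2014)].

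As the index is a property of small jumps, it can be learned only from prices sampled at very high frequency, and these are the prices most affected by microstructure noise. Aït-Sahalia and Jacod (2009) and Bull (2016) develop their theory for noiseless data, and both leave the noise to future work. In this paper, we find the best possible accuracy under noise, including the constant, and give an estimate which attains it.

To state the problem, let $X_t$ be a semimartingale on $[0,1]$, with jumps $\Delta X_t$ and jump activity index
$$\beta=\inf\Big\{r\ge0:\sum_{s\le1}|\Delta X_s|^r<\infty\ \text{a.s.}\Big\}.$$
We observe
$$Y_i=X_{i/n}+\varepsilon_i,\qquad i=1,\dots,n.$$
As is usual, we suppose $X$ has a diffusion component, with volatility $\sigma_t$, and stable-like jumps: those larger than a small $x$ arrive at a rate close to $a_tx^{-\beta}$. The processes $\sigma_t$ and $a_t$ are random and unknown.

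Without noise, Aït-Sahalia and Jacod (2009) obtained the rate $n^{-\beta/10}$, and Jing et al. (2012) the rate $n^{-\beta/8}$. The information calculations of Aït-Sahalia and Jacod (2012) gave the target $n^{-\beta/4}$, up to logarithms. Reiß (2013) came within a factor $n^\epsilon$ of it for Lévy processes, and Bull (2016) did so for semimartingales. Mies (2020) removed this factor for Lévy processes. Bayraktar and Clément (2025) then proved local asymptotic normality, at rate $(\log n/n)^{\beta/4}$, for a Brownian motion plus a symmetric stable process, and attained that rate for parametric stochastic differential equations.

With noise, Jing, Kong and Liu (2011) showed that uncorrected estimates can fail badly, and gave an asymptotically normal estimate using smoothed data. Jacod and Todorov (2018) gave estimates based on local empirical characteristic functions of pre-averaged data. Since pre-averaging leaves about $\sqrt n$ effective observations, the exponent $\beta/8$ is the natural one to expect. However, we know of no earlier lower bound for this problem, and of no result giving its exact rate or optimal variance.

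We will show that, when the noise has Fisher information $I$ for location, the problem is governed by the threshold
$$u_t=\Big(\frac{(2-\beta)\,\sigma_t\log n}{\sqrt{nI}}\Big)^{1/2}.\tag{1}$$
Consider an oracle who sees every stable-like jump larger than $u_t$, without error, and applies the estimate of Hill (1975) to them. Our first result is that this oracle's estimate can be reproduced from the noisy data, up to a negligible error. It holds for every $\beta\in(0,2)$, and allows leverage, volatility jumps, asymmetric price jumps and an unknown noise law.

Our second result is that no estimate can do better. In models without leverage, the local likelihood ratio of the noisy data is asymptotically the same random variable as that of the oracle. The optimal variance is therefore $\beta^2$ divided by the expected number of jumps above $u_t$. The noiseless information found by Bayraktar and Clément can be read in the same way, but their proof expands the density of independent increments. With noise there is no such product structure, and we argue instead by changes of measure.

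Section 2 constructs the estimate, Section 3 states the results, and Section 4 proves them.

## 2. Jump activity estimates

The oracle would estimate $\beta$ by the zero of the score
$$\alpha\mapsto\sum_x\big(1/\alpha-\log|x|\big)1_{|x|>1},\tag{2}$$
where $x$ runs over the jumps, each divided by the current threshold. We imitate this score in three steps: we filter the data, tune the filter locally, and correct for bias. There is one tuning parameter, an integer $J\ge2$. We write $h=n^{-1/2}$.

We first describe the filters. Fix a sequence $\rho_1,\rho_2,\dots$ of smooth compactly supported functions, dense in the uniform norm among all continuous compactly supported functions. For $y\in\mathbb R^J$ with mean $\bar y$, define the location estimates
$$T_j(y)=\bar y+J^{-1}\sum_{i=1}^J\rho_j(y_i-\bar y).$$
As in adaptive location estimation [Stone (1975)], these will let us replace the variance of the noise by $1/I$.

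A *filter* is a pair $(j,\theta)$, with $j\le J$ and $\theta\in\{1/J,2/J,\dots,J\}$. Set
$$g(y)=(e^{-|y-J|}-e^{-J})_+,\qquad g_t(s)=g\Big(\frac{s-t}{\theta h}\Big),\qquad t_k=\frac{kJ}n,$$
and define the filtered process
$$Z_t=\sum_kd_k\,T_j(Y_{kJ+1},\dots,Y_{kJ+J}),\qquad d_k=g_t(t_{k-1})-g_t(t_k).$$
This is a form of pre-averaging [Jacod et al. (2009)], and uses only observations in the window $(t,t+w]$, where $w=3J^2h$. For exponential weights, and the efficient estimation of a single jump under noise, see Koike (2017) and Bibinger, Neely and Winkelmann (2019).

Next, we choose the filter with the smallest local variance. Let $m=\lceil h^{-1/(12J)}\rceil$, and divide time into blocks $[kmw,(k+1)mw)$. For $t$ in block $k\ge1$, and each filter, compute from the preceding block the variance estimate
$$-2\log\Big(\frac1m\sum_{l=0}^{m-1}\cos\big(Z_{(k-1)mw+lw}/\sqrt h\big)\Big),\tag{3}$$
replaced by 1 if the average is not in $(0,1)$. At time $t$ we use the first filter minimising (3). We write $\hat\theta_t$ for its bandwidth, and $\hat v_t$ for the minimum.

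For a threshold level $\kappa>0$, and $M=48J$, we then set
$$v_*=\frac1{\kappa\log(1/h)},\qquad \hat u_t=\Big(\frac{h\hat v_t}{v_*}\Big)^{1/2},\qquad z_t=\big(Z_{t+(l-1)w}/\hat u_t\big)_{l=1}^M.$$
Every coordinate of $z_t$ uses the filter chosen at $t$, and has a Gaussian part with variance close to $v_*$.

We now turn to the score. Let $f$ be a smooth even function, nondecreasing in $|x|$, equal to 0 for $|x|\le1$ and to 1 for $|x|\ge1+1/J$. Let $\varphi(x)=xf'(x)$. A jump $x$ makes the filtered process trace out a copy of $xg$, and for even $F$,
$$\frac12\int F(xe^{-|y|})\,dy=\int_0^{|x|}F(z)\frac{dz}z.$$
Integrating $F=\varphi/\alpha-f$ along the filtered process thus gives a smoothed version of (2).

This version is biased, since the diffusion and noise blur each jump, jumps overlap, and some exceedances involve no jump at all. To describe these effects, let $\nu_\alpha(dx)=\alpha x^{-1-\alpha}1_{x>0}\,dx$ and $N_*\sim N(0,v_*)$. For $\vartheta\in\mathbb R^4$, define
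$$\mathcal A_\vartheta F(z)=\vartheta_1F'(z)+\tfrac12\vartheta_2F''(z)+\int\big(F(z+x)-F(z)-x1_{|x|\le1}F'(z)\big)\big(\vartheta_3\nu_\alpha(dx)+\vartheta_4\nu_\alpha(-dx)\big),$$
$$P_F(\vartheta)=\sum_{k=0}^M\frac1{k!}\mathbb E[\mathcal A_\vartheta^kF(N_*)].$$
Thus $P_F$ is the Taylor polynomial for the mean of $F$, when $N_*$ is perturbed by a drift, a change of variance, and stable jumps of each sign.

We measure these four perturbations using
$$f_1=\sin,\qquad f_2=1-\cos,\qquad f_3=\varphi1_{(0,\infty)},\qquad f_4=\varphi1_{(-\infty,0)},$$
centred as $\tilde f_i=f_i-\mathbb Ef_i(N_*)$. Lemma 3 shows that for large $n$, there is a unique polynomial
$$Q_\alpha(y)=\sum_{k=0}^M\ \sum_{4\ge i_1\ge\dots\ge i_k\ge1}Q_{i_1\dots i_k}(\alpha)\,y_{i_1}\cdots y_{i_k}$$
such that
$$P_f(\vartheta)=Q_\alpha\big(P_{\tilde f_1}(\vartheta),\dots,P_{\tilde f_4}(\vartheta)\big)+O(|\vartheta|^{M+1}).\tag{4}$$
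For smaller $n$, the estimate may be defined arbitrarily.

We estimate each monomial by a product over neighbouring windows, setting
$$\Psi_\alpha(z)=\sum_{k=0}^M\ \sum_{i_1\ge\dots\ge i_k}Q_{i_1\dots i_k}(\alpha)\,\tilde f_{i_1}(z_1)\cdots\tilde f_{i_k}(z_k)-f(z_1).$$
The idea of cancelling this bias to a high finite order is due to Reiß (2013) and Bull (2016). Our use of products follows multipower variation [Barndorff-Nielsen and Shephard (2004)] and higher-order influence functions [Robins et al. (2008)]. Here it ensures that the correction adds no asymptotic variance.

Our estimated score is
$$H(\alpha)=\int_{\mathcal T}\frac{\Psi_\alpha(z_t)}{2\hat\theta_th}\,dt,\qquad \mathcal T=[mw,1-Mw].$$
Let $\hat\beta(\kappa)$ be the smallest minimiser of $|H|$ over $[1/J,2-1/J]$. Using $\hat\beta(2)$ as a pilot, we finally set
$$\hat\kappa=\lceil J(2-\hat\beta(2))+2\rceil/J,\qquad \hat\beta_n=\hat\beta(\hat\kappa),\qquad \hat\Gamma_n=|H'(\hat\beta_n)|,$$
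where $H'$ is computed at level $\hat\kappa$.

## 3. Theoretical results

We begin with our assumptions on the price and the noise. We write $\nu=\nu_\beta$, and $\nu(F)=\int F\,d\nu$.

**Assumption 1.** On a probability space with filtration $\mathcal F_t$,
$$X_t=X_0+\int_0^tb_s\,ds+\int_0^t\sigma_s\,dB_s+S_t+R_t,\qquad S_t=\int_0^t\gamma^+_s\,dL^+_s+\int_0^t\gamma^-_s\,dL^-_s,$$
where:

(i) $(B,L^+,L^-)$ is an $\mathcal F_t$-Lévy process with independent components, $B$ is a standard Brownian motion, and $L^\pm$ have Lévy triplet $(0,0,\nu)$ for the truncation $x1_{|x|\le1}$;

(ii) $b,\sigma,\gamma^\pm$ are predictable, and $R$ is adapted and equal to the sum of its jumps, with jump compensator $F_t(dx)\,dt$;

(iii) for some integer $A$, we have $2/A\le\beta\le2-2/A$,
$$|b_t|,\,|\gamma_t^\pm|\le A,\qquad 1/A\le\sigma_t\le A,\qquad\int1\wedge|x|^{\beta/2-1/A}\,F_t(dx)\le A,$$
and $\mathbb E(V_t-V_s)^2\le A|t-s|$ for $V=\sigma,\gamma^+,\gamma^-$.

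**Assumption 2.** The $\varepsilon_i$ are i.i.d., independent of $\mathcal F_1$, centred, and have a finite fourth moment. They have an absolutely continuous density $p$, with $I=\int p'^2/p<\infty$.

The coefficients and the residual jumps $R$ may depend on $B$ and $L^\pm$ in any adapted way. Our limit theorems for $\hat\beta_n$ also extend at once to models which agree, with probability arbitrarily close to one, with models satisfying Assumption 1.

After this localisation, the assumption covers tempered stable jumps, by thinning. It also covers the model of Bull (2016) when the volatility stays away from zero. There, matching quantiles with a stable process moves a jump of size $x$ by $O(x^{2+\epsilon})$, and the difference can be placed in $R$.

With $u_t$ as in (1), define
$$a_t=|\gamma_t^+|^\beta+|\gamma_t^-|^\beta,\qquad \delta_n=\Big(\frac{\log^2n}{n}\Big)^{\beta/8},\qquad \Gamma=\frac{I^{\beta/4}}{\beta^2(2-\beta)^{\beta/2}}\int_0^1a_t\sigma_t^{-\beta/2}\,dt.$$
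The number $N_n$ of jumps with $|\Delta S_s|>u_s$ has compensator $\int_0^1a_tu_t^{-\beta}dt=\beta^2\Gamma/\delta_n^2$. The oracle's estimate and normalised score are
$$\beta_n^*=\frac{N_n}{\sum_{s\le1}\log_+|\Delta S_s/u_s|},\qquad \Xi_n=\delta_n\sum_{s\le1}\psi(\Delta S_s/u_s),$$
where $\psi(x)=(1/\beta-\log|x|)1_{|x|>1}$. Below, $\xrightarrow{\rm sd}$ denotes stable convergence in distribution, and $Z$ is a standard Gaussian independent of the original probability space.

**Theorem 1.** *There is a deterministic sequence $J_n^*\to\infty$, not depending on the model, with the following property. Let $J=J_n\to\infty$ with $J_n\le J_n^*$. Under Assumptions 1 and 2, on the event $\Gamma>0$,*
$$\hat\beta_n=\beta_n^*+o_p(\delta_n),\qquad \frac{\hat\beta_n-\beta}{\delta_n}=\frac{\Xi_n}\Gamma+o_p(1)\xrightarrow{\rm sd}\frac Z{\sqrt\Gamma},\qquad \delta_n^2\hat\Gamma_n\xrightarrow p\Gamma.$$

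**Corollary 1.** *In the setting of Theorem 1, suppose $\mathbb P(\Gamma>0)>0$. Given $\Gamma>0$, the interval $\hat\beta_n\pm z\hat\Gamma_n^{-1/2}$ covers $\beta$ with probability tending to $\mathbb P(|Z|\le z)$.*

We next show that neither the rate nor the variance can be improved, even in the following smaller class of models.

**Assumption 3.** Assumptions 1 and 2 hold, and:

(i) $X_0\sim N(0,1)$, and $X_0$, $(B,L^+,L^-)$ and $\mathcal C=(b,\sigma,\gamma^\pm,R)$ are independent;

(ii) each of $|\gamma^\pm|$ is either identically zero or bounded away from zero, and they do not both vanish;

(iii) $p>0$, and $\int(p(x-y)-p(x))^2/p(x)\,dx=O(y^2)$ as $y\to0$.

Condition (iii) holds when $\log p$ is Lipschitz. It also holds whenever the noise has an independent Gaussian component, however small.

For $\tau\in\mathbb R$, let $\beta_\tau=\beta+\tau\delta_n$. Let $\mathbb P_\tau$ be the model in which $L^\pm$ have index $\beta_\tau$, and each nonzero $\gamma^\pm$ is replaced by
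$$\gamma_t^{\pm,\tau}=\gamma_t^\pm\,|\gamma_t^\pm/u_t|^{\beta/\beta_\tau-1}.$$
This changes the index while preserving the rate of jumps above $u_t$. For bounded $\tau$, we have $\gamma^{\pm,\tau}\to\gamma^\pm$ uniformly, and for large $n$ these models satisfy Assumption 1 with a common $A$.

Let $\Lambda_n$ be the likelihood ratio of $Y=(Y_i)_{i\le n}$ under $\mathbb P_\tau$ against $\mathbb P=\mathbb P_0$. The oracle's likelihood ratio is
$$\Lambda_n^*=\prod_{s:\,|\Delta S_s|>u_s}\frac{\beta_\tau}\beta\,|\Delta S_s/u_s|^{\beta-\beta_\tau}.$$

**Theorem 2.** *Under Assumption 3, for every bounded sequence $\tau=\tau_n$,*
$$\mathbb E|\Lambda_n-\Lambda_n^*|\to0,\qquad \log\Lambda_n=\tau\Xi_n-\tfrac12\tau^2\Gamma+o_p(1).$$

**Corollary 2.** *Under Assumption 3, let $\ell\ge0$ be a bounded continuous function, even and nondecreasing in $|x|$. For any estimates $\tilde\beta_n$,*
$$\lim_{K\to\infty}\liminf_{n\to\infty}\sup_{|\tau|\le K}\mathbb E_\tau\,\ell\Big(\frac{\tilde\beta_n-\beta_\tau}{\delta_n}\Big)\ge\mathbb E\,\ell\Big(\frac Z{\sqrt\Gamma}\Big).$$
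*The estimate of Theorem 1 attains equality.*

In practice the noise may also be discrete, heteroskedastic or serially dependent. For this case, define the *linear version* of our estimate by taking $t_k=k/n$ and $Z_t=\sum_kd_kY_{k+1}$, so that only the bandwidth is selected.

**Theorem 3.** *Let Assumption 1 hold, and suppose*
$$\varepsilon_i=\eta_{i/n}\sum_{l\ge0}c_le_{i-l},\qquad\sum_lc_l=1,\qquad\sum_ll|c_l|<\infty.$$
*Here $\eta$ satisfies the same conditions as $\sigma$, and the $e_i$ are i.i.d., independent of $\mathcal F_1$, with mean zero, variance one and a finite fourth moment. Then Theorem 1 and Corollary 1 hold for the linear version, with $I$ replaced by $\eta_t^{-2}$ in $u_t$, and under the integral defining $\Gamma$.*

For i.i.d. noise, the variance of the linear version thus exceeds the optimum by the factor $(I\operatorname{Var}\varepsilon_1)^{\beta/4}$, which equals one only for Gaussian noise.

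We note two limits to these results. The lower bound is proved under Assumption 3, so it does not assert optimality at each individual model with leverage. Also, the tuning constants were chosen to simplify the proofs, and we have not studied finite-sample performance.

## 4. Proofs

Section 4.1 collects the approximations we need, and Section 4.2 proves the theorems. We write $\delta=\delta_n$, and
$$\lambda=h/\delta^2=h^{1-\beta/2}(\log n)^{-\beta/2}.$$
This is the order of the probability that a window contains a jump above the threshold. The bias we can tolerate in each window is $o(h/\delta)$, where
$$h/\delta=\sqrt{h\lambda}=h^{1-\beta/4}(\log n)^{-\beta/4},\qquad h\ll h/\delta\ll\lambda.$$

Let $\mathcal P_J$ be the class of models satisfying Assumptions 1 and 2 with $A=J$, $\mathbb E\varepsilon_1^4\le J$ and $I\le J$. These classes increase with $J$. Call $\kappa$ *admissible* if it is a multiple of $1/J$ lying in $[2-\beta+1/J,3]$.

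In Lemmas 1–4 and 6, $J$ is fixed. All constants $C$, and all $O$ and $o$ terms, are then uniform over $\mathcal P_J$, times, filters and admissible $\kappa$. We let $\mathcal G_t=\mathcal F_t\vee\sigma(\varepsilon_i:i\le nt)$.

### 4.1. Technical results

For a filter $(j,\theta)$, set
$$\eta_j^2=J\operatorname{Var}T_j(\varepsilon_1,\dots,\varepsilon_J),\qquad v_t=\theta\sigma_t^2\|g\|_2^2+\theta^{-1}\eta_j^2\|g'\|_2^2.$$
As $T_j$ is translation equivariant, the Cramér–Rao inequality gives $\eta_j^2\ge1/I$. As it is Lipschitz, $\eta_j^2\le C$. We first approximate $Z_t$ by a Lévy integral.

**Lemma 1.** *Let $0\le t'\le t\le1-w$. There is a variable $\xi_t\sim N(0,h\eta_j^2\|g'\|_2^2/\theta)$, depending only on the noise in $(t,t+w]$ and on independent randomisation, such that*
$$\bar Z_t=\sigma_{t'}\int g_t\,dB+\sum_\pm\gamma_{t'}^\pm\int g_t\,dL^\pm+\xi_t$$
*satisfies $|Z_t-\bar Z_t|\le E_1+E_2$, for nonnegative variables with*
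$$\mathbb EE_1^2\le Ch(h+t-t'),\qquad\mathbb E[1\wedge (E_2/\sqrt h)]\le Ch^{1-\beta/4+1/(2J)}.$$

*Proof.* Let $E_2$ be a large constant times the sum, over the window, of $|\Delta R_s|$ and of the jumps of $L^\pm$ exceeding 1. With $r=\beta/2-1/J\in[0,1)$, we have $1\wedge(|x|/\sqrt h)\le h^{-r/2}(1\wedge|x|^r)$. Subadditivity then gives the bound on $E_2$.

Let $X'$ be $X$ with $R$ and these large jumps removed, so that $\|X'_s-X'_{s'}\|_2\le C|s-s'|^{1/2}$. Let $T^{(k)}$ be $T_j$ applied to the $k$th block of noise, minus its mean. We have $\sum d_k=0$ and $\sum|d_k|\le2$. Since $T_j$ is equivariant and Lipschitz,
$$Z_t=\sum_kd_kX'_{t_k}+\sum_kd_kT^{(k)}+O_{L^2}(h)+O(E_2).$$

Integrating by parts, the first sum differs from $\int g_t\,dX'$ by
$$\sum_k\int_{t_{k-1}}^{t_k}g_t'(s)(X'_s-X'_{t_k})\,ds=O_{L^2}(h).$$
The drift contributes $O(h)$. By the Itô isometry, freezing $\sigma$ and $\gamma^\pm$ at $t'$ costs $Ch(h+t-t')$ in mean square. Restoring the large jumps of $L^\pm$ costs $O(E_2)$.

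For the second sum, we use the following bound [Rio (2009), Theorem 4.1; see also Bobkov (2018)]. A sum of independent centred variables $\zeta_k$, of total variance $V$, can be coupled to $N(0,V)$ with mean square error at most $C\sum\mathbb E\zeta_k^4/V$.

Here $\sum d_k^4=O(h^3)$. Since $g'$ has bounded variation,
$$V=J^{-1}\eta_j^2\sum_kd_k^2=h\eta_j^2\|g'\|_2^2/\theta+O(h^2).$$
The mean square error is thus $O(h^2)$, including after rescaling the Gaussian to the stated variance. ∎

For disjoint windows after $t'$, the variables $\bar Z_t$ are i.i.d. given $\mathcal G_{t'}$. Let $u\in[\sqrt h,1]$ be $\mathcal G_{t'}$-measurable. The conditional law of $\bar Z_t/u$ is infinitely divisible, with Gaussian variance $hv_{t'}/u^2$, drift $\vartheta_1$, and Lévy measure $\vartheta_3\nu(dx)+\vartheta_4\nu(-dx)$, where
$$\vartheta_3+\vartheta_4=\theta h\,a_{t'}u^{-\beta}\int g^\beta,\qquad|\vartheta_1|\le Ch(u^{-\beta}+u^{-1})\log n.\tag{5}$$
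Indeed, $cL^\pm$ has jump tail $|c|^\beta x^{-\beta}$, and drift of modulus $|c|^\beta\,|\int_{|c|}^1\beta x^{-\beta}dx|$. In particular, $\vartheta_1,\vartheta_3,\vartheta_4$ are all $O(h^{1/J}\log n)=o(m^{-1/4})$.

We next control the variance estimates.

**Lemma 2.** *For $t\in\mathcal T$, there is an event $\Omega_t\in\mathcal G_t$, with $\mathbb P(\Omega_t^c)=o(h/\delta)$, on which (3) is within $Cm^{-1/4}$ of $v_t$ for every filter.*

*Proof.* Apply Lemma 1 to the $m$ windows in (3), with $t'$ the start of their block. By Markov's inequality, the probability that any of the errors exceeds $2m^{-1/4}\sqrt h$ is at most
$$Cm^3h^{1-\beta/4+1/(2J)}=O(h^{1-\beta/4+1/(4J)})=o(h/\delta).$$
The same bound holds for $\mathbb P(|v_t-v_{t'}|>m^{-1/4})$.

By (5), the variables $\cos(\bar Z/\sqrt h)$ have conditional mean $e^{-v_{t'}/2}+o(m^{-1/4})$. By Hoeffding's inequality, their average is within $m^{-1/4}$ of this mean, except with probability $2e^{-\sqrt m/2}$. The result follows, since $1/C\le v_{t'}\le C$, and there are finitely many filters. ∎

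The next lemma shows that our bias correction is small.

**Lemma 3.** *For large $n$, and all $\alpha\in[1/J,2-1/J]$, the polynomial $Q_\alpha$ exists, is unique, and has uniformly bounded coefficients. Moreover,*
$$\Psi_\alpha(z)=\varphi(z_1)/\alpha-f(z_1)+U_\alpha(z)+V_\alpha(z),$$
*where $V_\alpha$, $\nabla V_\alpha$ and $\partial_\alpha V_\alpha$ are uniformly $o(\lambda)$, the functions $U_\alpha$ are uniformly Lipschitz, and*
$$|U_\alpha(z)|+|\partial_\alpha U_\alpha(z)|\le\varphi(z_1)\big(C(1\wedge|z_2|)+o(1)\big).$$

*Proof.* The four operators making up $\mathcal A_\vartheta$, and their $\alpha$-derivatives, are uniformly bounded from $C_b^{k+2}$ to $C_b^k$. As $v_*\to0$, the coefficients of $P_f$ and $P_{f_i}$ thus converge, in $C^1$ as functions of $\alpha$, to their values with $N_*=0$.

In this limit, the Jacobian of $(P_{\tilde f_i})_{i\le4}$ at $\vartheta=0$ is upper triangular, with diagonal $1,\frac12,\nu_\alpha(\varphi),\nu_\alpha(\varphi)$. For large $n$, we can therefore solve (4) uniquely, one degree at a time. Each coefficient of $Q_\alpha$ is a fixed polynomial in the coefficients of $P_f$ and $P_{f_i}$, and the reciprocal of the Jacobian determinant. These coefficients are hence bounded in $C^1$.

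In the limit, $\nabla P_f(0)=(0,0,\nu_\alpha(f),\nu_\alpha(f))$. Integration by parts gives $\nu_\alpha(\varphi)=\alpha\nu_\alpha(f)$. The linear coefficients $Q_3(\alpha)$ and $Q_4(\alpha)$ thus tend to $1/\alpha$ in $C^1$.

Call a monomial *pure* if it involves neither index 3 nor index 4. Since $f,f_3,f_4$ vanish on $[-1,1]$, the pure coefficients of $P_f,P_{f_3},P_{f_4}$ are
$$O(\mathbb P(|N_*|\ge1))=O(h^{\kappa/2})=o(\lambda),$$
and they do not depend on $\alpha$. If they were zero, then setting $\vartheta_3=\vartheta_4=0$ in (4) would force $Q_\alpha(y_1,y_2,0,0)\equiv0$, as $(P_{\tilde f_1},P_{\tilde f_2})$ is locally invertible in $(\vartheta_1,\vartheta_2)$. By the polynomial dependence above, the pure coefficients of $Q_\alpha$ are therefore $o(\lambda)$ in $C^1$.

Place the pure terms of $\Psi_\alpha$ in $V_\alpha$. Every other term has first factor $f_i(z_1)-\mathbb Ef_i(N_*)$, with $i\in\{3,4\}$. Place in $V_\alpha$ also the parts containing $\mathbb Ef_i(N_*)=o(\lambda)$.

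What remains for $U_\alpha$ are the terms $(Q_i(\alpha)-1/\alpha)f_i(z_1)$, and bounded multiples of $f_i(z_1)\tilde f_{i'}(z_2)$, for $i\in\{3,4\}$. As $|\tilde f_{i'}(z_2)|\le C(1\wedge|z_2|)+o(1)$, the result follows. ∎

We now study the approximating law. Set $\zeta=1/(48J)$.

**Lemma 4.** *Let $\bar z_1,\dots,\bar z_M$ be i.i.d. and infinitely divisible, with drift $\vartheta_1$, Gaussian variance $v_*+\vartheta_2$, and Lévy measure $\vartheta_3\nu(dx)+\vartheta_4\nu(-dx)$. Suppose $|\vartheta|\le Cm^{-1/4}$ and $\vartheta_3+\vartheta_4\le C\lambda$. Then:*

*(i) $\mathbb P(|\bar z_1|>1-\zeta)=O(\lambda)$, and $\mathbb E[1\wedge|\bar z_1|]=o(1)$;*

*(ii) for $F=f$ or $\varphi$, and $k=1,2$, we have $\mathbb E|F(\bar z_1)-\sum_xF(x)|^k=o(\lambda)$, where $x$ runs over the jumps in the Lévy–Itô decomposition of $\bar z_1$;*

*(iii) $\mathbb E\Psi_\beta(\bar z)=o(h)$.*

*Proof.* Let $z'$ be $\bar z_1$ with its jumps larger than $\zeta$ removed. The number of these jumps is Poisson with mean $O(\lambda)$, and they are independent of $z'$. The variable $z'$ is the sum of a drift $o(1)$, a Gaussian, and a compensated sum $z''$ of small jumps, of variance $O(\lambda)$.

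For $y=\pm\zeta^{-1}\log(1/\lambda)$, we have $\log\mathbb Ee^{yz''}\le C\lambda e^{|y|\zeta}=C$. Hence $\mathbb P(|z''|>2\zeta)=O(\lambda^2)$.

Also, $1/(v_*+\vartheta_2)=1/v_*+o(1)$, and
$$(1-4\zeta)^2\kappa\ge\kappa-24\zeta\ge2-\beta+1/(2J).$$
The Gaussian part thus exceeds $1-4\zeta$ in modulus with probability $O(h^{1-\beta/2+1/(4J)})$. We conclude that
$$\mathbb P(|z'|>1-\zeta)=o(\lambda),\qquad\mathbb Ez'^2=o(1),$$
which gives (i).

For (ii), only the jumps larger than $\zeta$ enter the sum. If there are none, the difference is $F(z')$, which is nonzero with probability $o(\lambda)$. If there is one, the difference is at most $C(1\wedge|z'|)$, contributing $O(\lambda)o(1)$. Two or more contribute $O(\lambda^2)$.

For (iii), let $\mathbb E_s$ denote expectation with parameter $s\vartheta$, $s\in[0,1]$. For $F\in C_b^\infty$, and $\alpha=\beta$, we have $\partial_s\mathbb E_sF=\mathbb E_s\mathcal A_\vartheta F$. Taylor's theorem then gives $\mathbb EF(\bar z_1)=P_F(\vartheta)+O(|\vartheta|^{M+1})$. By independence and (4),
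$$\mathbb E\Psi_\beta(\bar z)=Q_\beta\big((\mathbb E\tilde f_i(\bar z_1))_{i\le4}\big)-\mathbb Ef(\bar z_1)=O(m^{-(M+1)/4})=o(h).\qquad∎$$

Our last technical result measures the cost of imitating a jump using the diffusion and noise. Work under Assumption 3, conditionally on $\mathcal C$. Extend the increments of $B$ to $[-1,2]$, so that $X_0=B_0-B_{-1}$, and set $\sigma=1$ outside $[0,1]$.

A *ramp* is a nondecreasing Lipschitz function $\chi$, rising from 0 to 1 over a compact interval. Define its energy
$$\mathcal E(\chi)=2\int\big(\chi'(y)^2+(1_{y\ge0}-\chi(y))^2\big)\,dy.$$
By truncating and renormalising $\chi'(y)=e^{-|y|}/2$, we can make $\mathcal E(\chi)$ arbitrarily close to 1.

Let $h_t=h/(\sigma_t\sqrt I)$, $\chi_t(s)=\chi((s-t)/h_t)$, and $\mathbf 1_t=(1_{i/n\ge t})_{i\le n}$. Given $\omega=(B,\varepsilon)$, define $\omega^{t,x}$ by the shifts
$$dB_s\mapsto dB_s+x\chi_t'(s)\sigma_s^{-1}ds,\qquad\varepsilon_i\mapsto\varepsilon_i+x(1_{i/n\ge t}-\chi_t(i/n)).$$
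Together these add exactly $x\mathbf 1_t$ to $Y$, as would a jump $x$ at time $t$. Let $D_{t,x}(\omega)$ be the density of the law of $\omega^{t,x}$ relative to that of $\omega$. It depends only on the Brownian increments and noises which are shifted, all of which lie within $Ch$ of $t$.

**Lemma 5.** *For a fixed ramp, and large $n$:*

*(i) $\mathbb ED_{t,x}^2\le\exp(Cx^2/h)$ for all $t\in[0,1]$ and $|x|\le u_t$;*

*(ii) for $c,q\in(0,1)$ and almost every $t$, uniformly in $|x|\le cu_t$,*
$$\log\mathbb ED_{t,x}^{1+q}\le\big(q(1+q)c^2\mathcal E(\chi)+o(1)\big)\log(1/\lambda).$$

*Proof.* Let $r_y=p(\varepsilon_1-y)/p(\varepsilon_1)$, and $y_i=x(1_{i/n\ge t}-\chi_t(i/n))$. By the Cameron–Martin formula, for $q\in(0,1]$,
$$\log\mathbb ED_{t,x}^{1+q}=\frac{q(1+q)}2x^2\int\frac{\chi_t'(s)^2}{\sigma_s^2}\,ds+\sum_i\log\mathbb Er_{y_i}^{1+q}.$$
Part (i) follows, as $\mathbb Er_y^2=1+O(y^2)$, and only $O(1/h)$ of the $y_i$ are nonzero.

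For (ii), we claim that
$$\mathbb Er_y^{1+q}=1+\tfrac12q(1+q)Iy^2+o(y^2).$$
Let $\Phi(r)=r^{1+q}-1-(1+q)(r-1)$, so that $\mathbb Er_y^{1+q}=1+\mathbb E\Phi(r_y)$. Since $I<\infty$, the variables $(\sqrt{r_y}-1)/y$ converge in $L^2$ to $-p'(\varepsilon_1)/(2p(\varepsilon_1))$. The ratio $\Phi(r)/(\sqrt r-1)^2$ is bounded on $[0,K]$, and tends to $2q(1+q)$ as $r\to1$. For $K\ge2$, we deduce that
$$y^{-2}\mathbb E[\Phi(r_y)1_{r_y\le K}]\to q(1+q)I/2.$$
For $r>K$, we have $0\le\Phi(r)\le4K^{q-1}(r-1)^2$, which contributes $O(K^{q-1}y^2)$. Letting $K\to\infty$ proves the claim.

At a Lebesgue point $t$ of $\sigma^{-2}$, we thus obtain
$$\log\mathbb ED_{t,x}^{1+q}\le(1+o(1))\frac{q(1+q)}2\,x^2\,\frac{\sqrt I}{h\sigma_t}\,\frac{\mathcal E(\chi)}2.$$
The result follows from (1), since $\log(1/\lambda)\sim(2-\beta)(\log n)/4$. ∎

### 4.2. Main proofs

We first expand the estimated score, for fixed $J$. Let $v_t^J$ be the minimum of $v_t$ over all filters, and define
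$$u_t^J=(hv_t^J/v_*)^{1/2},\qquad F_0=\varphi/\beta-f,\qquad\psi_J(x)=\frac12\int F_0(xg(y))\,dy,$$
$$G=\frac{\delta^2}2\,\nu(\varphi)\Big(\int g^\beta\Big)\int_0^1a_t(u_t^J)^{-\beta}\,dt.$$
As $\nu(F_0)=0$, by scaling $\nu(F_0(c\,\cdot))=0$ for every $c\in\mathbb R$.

**Lemma 6.** *Let $r_n(J)$ be the maximum, over admissible $\kappa$, of*
$$\sup_\alpha\big|\delta^2H'(\alpha)+G/\alpha^2\big|+\delta\,\Big|H(\beta)-\sum_{s\le1}\psi_J(\Delta S_s/u_s^J)\Big|.$$
*Then $\sup_{\mathcal P_J}\mathbb Er_n(J)\to0$.*

*Proof.* Fix $t\in\mathcal T$. The selected filter is $\mathcal G_t$-measurable, and takes finitely many values. We may thus apply Lemma 1, with $t'=t$, to the $M$ windows in $z_t$. Let $\bar z$ be the vector of approximations, divided by $\hat u_t$.

On $\Omega_t$, we have $\hat u_t=u_t^J(1+O(m^{-1/4}))\asymp\sqrt{h\log n}$. By (5), Lemma 4 then applies to $\bar z$, given $\mathcal G_t$. Also on $\Omega_t$, we have $|z_t-\bar z|\le E_1'+E_2'$, where
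$$\mathbb EE_1'^2\le Ch/\log n,\qquad\mathbb E[1\wedge E_2']=o(h/\delta).$$

Let $F:\mathbb R^M\to\mathbb R$ be bounded and Lipschitz, and vanish when $|z_1|\le1$. Then
$$|F(z_t)-F(\bar z)|\le C(1\wedge|z_t-\bar z|)1_{|\bar z_1|>1-\zeta}+C1_{|z_t-\bar z|>\zeta}.$$
By Cauchy–Schwarz, Lemma 2 and Lemma 4(i),
$$\mathbb E|F(z_t)-F(\bar z)|\le C\sqrt{h\lambda/\log n}+o(h/\delta)=o(h/\delta).\tag{6}$$
This bound also holds for $F=V_\beta$, since by Lemma 3 the left side is then $o(\lambda\sqrt h)+o(h/\delta)$. It therefore holds for $F=\Psi_\beta$.

We will sum these bounds as follows. If $W_t$ is $\mathcal G_{t+Mw}$-measurable, the variables $(W_t-\mathbb E[W_t\mid\mathcal G_t])/\hat\theta_t$ are orthogonal at lags exceeding $Mw$. Hence
$$\mathbb E\Big|\int_{\mathcal T}\frac{W_t}{2\hat\theta_th}\,dt\Big|\le\frac Ch\sup_t\mathbb E\big|\mathbb E[W_t\mid\mathcal G_t]\big|+\frac C{\sqrt h}\sup_t\|W_t\|_2.\tag{7}$$

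We begin with $H'$. By (6), Lemma 4(i) and conditional independence,
$$\mathbb E\varphi(z_{t,1})=O(\lambda),\qquad\mathbb E[\varphi(z_{t,1})(1\wedge|z_{t,2}|)]=o(\lambda).\tag{8}$$
By Lemma 3, the supremum over $\alpha$ of the contribution of $U_\alpha$ and $V_\alpha$ to $H'$ thus has mean $o(\lambda/h)=o(\delta^{-2})$. For the main term, take
$$W_t=\varphi(z_{t,1})-\hat\theta_th\,a_t(u_t^J)^{-\beta}\nu(\varphi)\int g^\beta.$$
By (5), (6) and Lemma 4(ii), its conditional mean is $o(\lambda)$ in $L^1$, while $\mathbb EW_t^2=O(\lambda)$. The right side of (7) is then $o(\delta^{-2})$, which proves the claim for $H'$.

For $H(\beta)$, let $g_t$ use the bandwidth $\hat\theta_t$, and set
$$K_t=\sum_sF_0\big(g_t(s)\Delta S_s/u_s^J\big),\qquad\bar K_t=\sum_\pm\sum_sF_0\big(g_t(s)\gamma_t^\pm\Delta L_s^\pm/\hat u_t\big).$$
Both sums have compensator zero. Taking $W_t=\Psi_\beta(z_t)-K_t$, we obtain from (6) and Lemma 4(iii) that
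$$\mathbb E\big|\mathbb E[W_t\mid\mathcal G_t]\big|=o(h/\delta).$$

We claim also that $\mathbb EW_t^2=o(\lambda)$. The event $\Omega_t^c$ is negligible, as $\Psi_\beta$ and $\mathbb E[K_t^2\mid\mathcal G_t]$ are bounded. On $\Omega_t$, the difference $\Psi_\beta(z_t)-\bar K_t$ has mean square $o(\lambda)$, by Lemma 3, (6), (8) and Lemma 4(ii).

It remains to compare $K_t$ with $\bar K_t$. Let $\bar u=\sqrt{h\log n}$, so that $\bar u^{-\beta}=\delta^{-2}$. The Itô isometry and scaling give
$$\mathbb E[(K_t-\bar K_t)^21_{\Omega_t}]=\delta^{-2}\sum_\pm\int_t^{t+w}\mathbb E\Big[1_{\Omega_t}\big\|F_0(c_s^\pm\,\cdot)-F_0(\bar c_s^\pm\,\cdot)\big\|_{L^2(\nu)}^2\Big]ds,$$
where $c_s^\pm=g_t(s)\gamma_s^\pm\bar u/u_s^J$ and $\bar c_s^\pm=g_t(s)\gamma_t^\pm\bar u/\hat u_t$. On $\Omega_t$, these numbers are bounded, and their difference tends to zero in $L^1$. The map $c\mapsto F_0(c\,\cdot)\in L^2(\nu)$ is uniformly continuous on compact sets, uniformly in $\beta$. The display is therefore $o(\lambda)$, proving the claim.

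By (7), we may now replace $\Psi_\beta(z_t)$ with $K_t$ in $H(\beta)$, at a cost $o(1/\delta)$ in $L^1$. This gives $\sum_s\psi^{(s)}(\Delta S_s/u_s^J)$, where
$$\psi^{(s)}(x)=\int_{\mathcal T}\frac{F_0(g_t(s)x)}{2\hat\theta_th}\,dt.$$
These functions are predictable, even and uniformly bounded. They vanish on $[-1,1]$, and satisfy $\nu(\psi^{(s)})=0$.

Moreover, $\psi^{(s)}=\psi_J$ whenever $[s-w,s]$ lies within both $\mathcal T$ and a single block. The remaining times have measure $O(1/m+mw)=o(1)$. By the Itô isometry, replacing $\psi^{(s)}$ with $\psi_J$ costs $o(1/\delta)$ in $L^2$. ∎

We next give a limit theorem for the oracle score.

**Lemma 7.** *Under Assumptions 1 and 2, $\Xi_n\xrightarrow{\rm sd}\sqrt\Gamma Z$.*

*Proof.* Let $\Xi_{n,t}$ and $\Gamma_t$ be defined as $\Xi_n$ and $\Gamma$, but over $[0,t]$. Since $\nu(\psi)=0$ and $\nu(\psi^2)=\beta^{-2}$, the process $\Xi_{n,t}$ is a martingale with predictable variation $\Gamma_t$.

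Fix $y\in\mathbb R$. As $\nu(|\psi|^3)<\infty$, Itô's formula shows that $\exp(iy\Xi_{n,t}+y^2\Gamma_t/2)-1$ is the sum of a term $O(\delta)$, and a purely discontinuous martingale with jumps at most $C|\Delta\Xi_{n,t}|$. For any bounded martingale $N$, we thus have
$$\big|\mathbb E[N_1(e^{iy\Xi_n+y^2\Gamma/2}-1)]\big|\le C\delta+C\,\mathbb E\sum_s|\Delta\Xi_{n,s}||\Delta N_s|.$$

Split the sum according to whether $|\Delta S_s|>\epsilon$. By Cauchy–Schwarz, its mean is at most
$$C_\epsilon\,\delta\log n+C\Big(\mathbb E\sum_s(\Delta N_s)^21_{0<|\Delta S_s|\le\epsilon}\Big)^{1/2}.$$
This vanishes on letting $n\to\infty$, and then $\epsilon\to0$. Taking $N_1=Ve^{-y^2\Gamma/2}$, for any bounded $\mathcal F_1$-measurable $V$, gives $\mathbb E[Ve^{iy\Xi_n}]\to\mathbb E[Ve^{-y^2\Gamma/2}]$. As $\Xi_n$ and $\Gamma$ are $\mathcal F_1$-measurable, this suffices. ∎

*Proof of Theorem 1.* By Lemma 6, we can choose $J_n^*\to\infty$ so slowly that $J_n^*=O(\log n)$, and
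$$\max_{J\le J_n^*}\ \sup_{\mathcal P_J}\mathbb Er_n(J)\to0.$$
Any fixed model lies in $\mathcal P_{J_n}$ for large $n$, so $r_n(J_n)\xrightarrow p0$. We now find the limits, as $J\to\infty$, of the quantities in Lemma 6.

For fixed $j$, a second-order Taylor expansion of $\rho_j$, using the fourth moment of the noise, gives
$$\sqrt J\big(T_j(\varepsilon)-\mathbb E\rho_j(\varepsilon_1)\big)=\frac1{\sqrt J}\sum_{i=1}^J\Big(\rho_j(\varepsilon_i)-\mathbb E\rho_j(\varepsilon_1)+(1-\mathbb E\rho_j'(\varepsilon_1))\varepsilon_i\Big)+o_{L^2}(1).$$
We can choose $\rho_j$ arbitrarily close in $L^2(p)$ to $-p'/(Ip)$. Then $\mathbb E\rho_j'(\varepsilon_1)=-\int\rho_jp'$ is close to 1, and the limit of $\eta_j^2$ is close to $1/I$. Since always $\eta_j^2\ge1/I$, we deduce that $\min_{j\le J}\eta_j^2\to1/I$.

As $\|g\|_2$ and $\|g'\|_2$ tend to 1, it follows that, uniformly in time and over sample paths,
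$$v_t^J\to\min_{\theta>0}\Big(\theta\sigma_t^2+\frac1{\theta I}\Big)=\frac{2\sigma_t}{\sqrt I}.$$

We also have $\nu(\varphi)\to\beta$ and $\int g^\beta\to2/\beta$. A change of variables gives
$$\psi_J(x)=\int_0^{|x|(1-e^{-J})}\frac{zf'(z)/\beta-f(z)}{z+|x|e^{-J}}\,dz.$$
This converges to $\psi(x)$, and is bounded in modulus by $(1/\beta+\log|x|)1_{|x|>1}$. Hence $\psi_J\to\psi$ in $L^2(\nu)$.

Now let $\kappa_n$ be deterministic and admissible, with $\kappa_n\to c^2(2-\beta)$ for some $c\ge1$. Then $u_t^J/u_t\to c$ uniformly, and $G\to c^{-\beta}\beta^2\Gamma$. By Lemma 6, the Itô isometry, and continuity of dilations in $L^2(\nu)$,
$$\delta H(\beta)=\delta\sum_s\psi\Big(\frac{\Delta S_s}{cu_s}\Big)+o_p(1)=O_p(1),\qquad\delta^2H'(\alpha)=-\frac G{\alpha^2}+o_p(1),$$
the latter uniformly in $\alpha$.

On the event $\Gamma>0$, with probability tending to one, $H$ is therefore strictly decreasing, and has a unique zero $\hat\beta(\kappa_n)=\beta+O_p(\delta)$. If $c=1$, the mean value theorem gives
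$$\frac{\hat\beta(\kappa_n)-\beta}\delta=\frac{\Xi_n}\Gamma+o_p(1),\qquad\delta^2|H'(\hat\beta(\kappa_n))|\xrightarrow p\Gamma.\tag{9}$$

Taking $\kappa_n=2$, we see that the pilot is within $1/J$ of $\beta$, with probability tending to one. The level $\hat\kappa$ then equals one of at most four deterministic admissible values in $[2-\beta+1/J,\,2-\beta+4/J]$. Each satisfies (9), and hence so does $\hat\kappa$. Stable convergence follows from Lemma 7.

Finally, $\Xi_n=\delta N_n(1/\beta-1/\beta_n^*)$, and $\delta^2N_n\xrightarrow p\beta^2\Gamma$. The oracle's estimate thus also satisfies the first expansion in (9). ∎

Corollary 1 follows at once. For the lower bound, we show that the jumps below the threshold carry no information about $\tau$.

**Lemma 8.** *Under Assumption 3, fix $c\in(0,1)$. Let $Y^c$ be the data with all jumps $|\Delta S_s|>cu_s$ removed. Given $\mathcal C$, the total variation distance between the laws of $Y^c$ under $\mathbb P_\tau$ and $\mathbb P_0$ tends to zero almost surely, uniformly over bounded $\tau$.*

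*Proof.* We condition on $\mathcal C$ throughout. Under $\mathbb P_\tau$, the jump measure $\mu$ of $S$ is Poisson, and independent of $\omega=(B,\varepsilon)$. Its intensity $\nu_t^\tau(dx)\,dt$ satisfies
$$\frac{d\nu_t^\tau}{d\nu_t^0}(x)=\frac{\beta_\tau}\beta|x/u_t|^{-\tau\delta},\qquad\partial_\tau\nu_t^\tau=\delta k_t\nu_t^\tau,\qquad k_t(x)=1/\beta_\tau-\log|x/u_t|.\tag{10}$$
The image of $\nu_t^\tau$ under $x\mapsto|x|/u_t$ is $a_tu_t^{-\beta}\nu_{\beta_\tau}$, and $a_tu_t^{-\beta}\le C\delta^{-2}$.

Let $F$ be a Schwartz function on $\mathbb R^n$, with $|F|\le1$. Such functions determine total variation, so it suffices to show that $\partial_\tau\mathbb E_\tau F(Y^c)\to0$, uniformly in $F$ and bounded $\tau$.

Let $c'\in(0,c)$ be a small constant, chosen below. Write $\mathsf S_xF(y)=F(y+x\mathbf 1_t)$, and let $\partial$ denote differentiation in the direction $\mathbf 1_t$. Fourier inversion and the Lévy–Khintchine formula give
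$$\partial_\tau\mathbb E_\tau F(Y^c)=\int_0^1\partial_\tau b_t^\tau\;\mathbb E_\tau[\partial F(Y^c)]\,dt+\delta\int_0^1\!\!\int_{|x|\le cu_t}\mathbb E_\tau\big[(\mathsf S_x-1-x1_{|x|\le c'u_t}\partial)F(Y^c)\big]k_t(x)\,\nu_t^\tau(dx)\,dt,\tag{11}$$
where, summing over the nonzero $\gamma^\pm$,
$$b_t^\tau=b_t-\sum_\pm\gamma_t^{\pm,\tau}\int_{c'u_t/|\gamma_t^{\pm,\tau}|}^1\beta_\tau x^{-\beta_\tau}\,dx.$$
We will write each part of (11) as $\mathbb E_\tau[F(Y^c)W]$, for a variable $W$ which does not depend on $F$, and tends to zero in $L^2$.

For the drift term, the Cameron–Martin formula gives $W=\int_0^1\partial_\tau b_t^\tau\,\sigma_t^{-1}dB_t$. This is small, since direct differentiation gives
$$|\partial_\tau b_t^\tau|\le C\delta(1+u_t^{1-\beta})\log^2n\to0.$$

Next consider $|x|\le c'u_t$. Let $D^-$ and $D^+$ be the densities for ramps rising on $[-1,0]$ and on $[0,1]$, respectively. These ramps shift disjoint parts of $\omega$, so the densities are independent, and
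$$\mathbb E_\tau[(\mathsf S_x-1)^2F(Y^c)]=\mathbb E_\tau[F(Y^c)(D_{t,x}^--1)(D_{t,x}^+-1)].$$
Telescoping the operators $2^l(\mathsf S_{x/2^l}-1)$ gives
$$\mathsf S_x-1-x\partial=\sum_{l\ge1}2^{l-1}(\mathsf S_{x/2^l}-1)^2.$$
The inner expectation in (11) therefore equals $\mathbb E_\tau[F(Y^c)W_{t,x}]$, for the centred variable
$$W_{t,x}=\sum_{l\ge1}2^{l-1}(D^-_{t,x/2^l}-1)(D^+_{t,x/2^l}-1).$$
By Lemma 5(i),
$$\|W_{t,x}\|_2\le C(x^2/h)e^{Cx^2/h}\le C(x/u_t)^2n^{Cc'^2}\log n,$$
with $C$ independent of $c'$. We fix $c'$ so small that
$$\|W_{t,x}\|_2\le C(x/u_t)^2\lambda^{-c/2}.\tag{12}$$

Now consider $c'u_t<|x|\le cu_t$. Choose a ramp and $q\in(0,1)$ with $(1+q)c\,\mathcal E(\chi)<1$, and define
$$\pi_{t,x}=1\{D_{t,x}(\omega^{t,x})>\lambda^{-c}\},\qquad W_{t,x}=D_{t,x}1\{D_{t,x}\le\lambda^{-c}\}+\pi_{t,x}-1.$$
Changing measure on the event $\pi_{t,x}=0$, we obtain
$$\mathbb E_\tau[(\mathsf S_x-1)F(Y^c)]=\mathbb E_\tau[F(Y^c)W_{t,x}]+\mathbb E_\tau[\pi_{t,x}(\mathsf S_x-1)F(Y^c)].\tag{13}$$
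The same identity with $F=1$ shows that $W_{t,x}$ is centred. It again satisfies (12), as $\mathbb E[D^21_{D\le\lambda^{-c}}]\le\lambda^{-c}$.

Combining the two ranges, set
$$W_t=\delta\int_{|x|\le cu_t}W_{t,x}k_t(x)\,\nu_t^\tau(dx).$$
By (12), $\|W_t\|_2\le C\delta^{-1}\lambda^{-c/2}$. The variables $W_t$ are centred, and independent at lags exceeding $Ch$. Hence
$$\mathbb E\Big(\int_0^1W_t\,dt\Big)^2\le Ch\delta^{-2}\lambda^{-c}=C\lambda^{1-c}\to0.$$

It remains to bound the last term in (13). We use Mecke's formula [Last and Penrose (2017), Theorem 4.1]: the expected sum of a functional over the points of a Poisson process equals the integral, against the intensity, of its expectation with that point added. Adding $(t,x)$ to $\mu$ adds $x\mathbf 1_t$ to $Y^c$. Applying the formula given $\omega$, the remaining part of (11) is thus $\mathbb E_\tau[F(Y^c)W]$, with
$$W=\delta\iint_{c'u_t<|x|\le cu_t}\pi_{t,x}k_t(x)\big(\mu(dt,dx)-\nu_t^\tau(dx)\,dt\big).$$
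By the Itô isometry, given $\omega$,
$$\mathbb E_\tau W^2\le C\int_0^1\!\!\int_{c'<|y|\le c}\mathbb E\pi_{t,yu_t}\,dy\,dt.$$
For almost every $t$, Lemma 5(ii) and our choice of ramp give
$$\mathbb E\pi_{t,x}=\mathbb E[D_{t,x}1\{D_{t,x}>\lambda^{-c}\}]\le\lambda^{cq}\,\mathbb ED_{t,x}^{1+q}\to0.$$
The result follows by bounded convergence. ∎

*Proof of Theorem 2.* For $c\in[\frac12,1]$, let $\Lambda_n^c$ be the likelihood ratio, given $\mathcal C$, of the jumps of $S$ larger than $cu_t$. The total intensity above $u_t$ does not depend on $\tau$, so $\Lambda_n^1=\Lambda_n^*$.

Under the measure $\Lambda_n^c\cdot\mathbb P$, given $\mathcal C$, these jumps have their $\mathbb P_\tau$-law, while $Y^c$ is independent of them and has its $\mathbb P_0$-law. By Lemma 8 and bounded convergence, for each $c<1$,
$$\mathbb E\big|\Lambda_n-\mathbb E[\Lambda_n^c\mid Y]\big|\to0.\tag{14}$$

A Poisson likelihood ratio, with intensity ratio $r$, has second moment $\exp\iint(r-1)^2\,\nu_t^0(dx)\,dt$. By (10), the exponent is $O(1)$ over the region $|x|>u_t$, and $O(1-c)$ over the region $cu_t<|x|\le u_t$. As these regions are conditionally independent,
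$$\mathbb E(\Lambda_n^*)^2\le C,\qquad\mathbb E|\Lambda_n^c-\Lambda_n^*|\le C\sqrt{1-c}.$$
Letting $c\uparrow1$, we see that (14) holds also for $c=1$.

We next remove the conditioning on $Y$. Expanding $\log(\beta_\tau/\beta)$, and using $\delta^2N_n\xrightarrow p\beta^2\Gamma$, we have
$$\log\Lambda_n^*=\tau\Xi_n-\tfrac12\tau^2\Gamma+o_p(1).$$
By Theorem 1, it follows that $\Lambda_n^*-\tilde\Lambda_n\xrightarrow p0$, where
$$\tilde\Lambda_n=\exp\big(\tau\delta\hat\Gamma_n(\hat\beta_n-\beta)-\tfrac12\tau^2\delta^2\hat\Gamma_n\big)$$
is a function of $Y$. For any $K>0$, we deduce that
$$\mathbb E\big|\Lambda_n^*-\mathbb E[\Lambda_n^*\mid Y]\big|\le2\,\mathbb E|\Lambda_n^*-\tilde\Lambda_n\wedge K|\le C/K+o(1).$$
Hence $\mathbb E|\Lambda_n-\Lambda_n^*|\to0$. As $\log\Lambda_n^*$ is tight, the expansion of $\log\Lambda_n$ follows. ∎

*Proof of Corollary 2.* By Theorems 1 and 2,
$$\log\Lambda_n=\tau\tilde\Xi_n-\tfrac12\tau^2\tilde\Gamma_n+o_p(1),$$
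for the statistics $\tilde\Xi_n=\delta\hat\Gamma_n(\hat\beta_n-\beta)$ and $\tilde\Gamma_n=\delta^2\hat\Gamma_n$. These converge jointly in law to $(\sqrt\Gamma Z,\Gamma)$, with $\Gamma>0$. The models $\mathbb P_\tau$ are thus locally asymptotically mixed normal, and the stated inequality is the Hájek–Le Cam minimax theorem for such families [Jeganathan (1983)].

By Le Cam's third lemma, along any convergent sequence $\tau_n$, the law of $(\hat\beta_n-\beta_{\tau_n})/\delta$ under $\mathbb P_{\tau_n}$ tends to that of $Z/\sqrt\Gamma$. A subsequence argument makes the convergence of risks uniform over $|\tau|\le K$, giving equality. ∎

*Proof of Theorem 3.* We define $\mathcal P_J$ using the bounds on $\eta$, $\mathbb Ee_1^4$ and $\sum(1+l)|c_l|$, and define $\mathcal G_t$ using the innovations $e_i$. In $v_t$, we replace $\eta_j$ by $\eta_t$. This preserves the bounds and mean-square continuity of $v_t$, so only the noise term in Lemma 1 needs a new argument.

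The sequence $\tilde\varepsilon_i=\sum_lc_le_{i-l}$ has bounded spectral density, and is independent of $\eta$. Freezing $\eta$ at $t'$ therefore costs, in mean square, at most
$$C\sum_kd_k^2\,\mathbb E(\eta_{(k+1)/n}-\eta_{t'})^2\le Ch(h+t-t').$$

We can also write $\tilde\varepsilon_i=e_i+\tilde e_{i-1}-\tilde e_i$, where $\tilde e_i=\sum_{l\ge0}(\sum_{l'>l}c_{l'})e_{i-l}$ is bounded in $L^2$. As $g'$ has bounded variation, $\sum|d_{k+1}-d_k|=O(h)$. Summation by parts then gives
$$\sum_kd_k\tilde\varepsilon_{k+1}=\sum_kd_ke_{k+1}+O_{L^2}(h).$$

We couple the last sum to a Gaussian as before, and multiply by $\eta_{t'}$. Lemma 1 thus holds with $\xi_t$ conditionally Gaussian given $\mathcal G_{t'}$, and disjoint windows remain conditionally independent. The rest of the proof of Theorem 1 is unchanged, now with $v_t^J\to2\sigma_t\eta_t$. ∎
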